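# Strichartz estimates for arbitrarily large potentials in weak $L^{n/2}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$ and let $V\in L^{n/2,\infty}(\mathbb R^n)$ be real and of any size. Assume only that $-\Delta+V:\dot H^1\to\dot H^{-1}$ is invertible, as it is for every $V\ge0$. We prove uniform resolvent estimates, all admissible global Strichartz estimates for the Schrödinger equation, and the non-endpoint Strichartz estimates for the wave equation. No repulsivity, regularity or condition at positive energies is needed. Among classes defined by a bound on the distribution function, $L^{n/2,\infty}$ cannot be enlarged.

## 1. Introduction

Throughout, $n\ge3$, $V$ is real, $L=-\Delta+V$, and
$$q=\frac{2n}{n-2},\qquad X=L^{q,2}(\mathbb R^n),\qquad X'=L^{q',2}(\mathbb R^n).$$
We call $V$ *subcritical* if, for some $\delta>0$,
$$\mathcal Q(v):=\int|\nabla v|^2+V|v|^2\ \ge\ \delta\|\nabla v\|_2^2\qquad(v\in C_c^\infty).\tag{1.1}$$

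### Previous results

Burq, Planchon, Stalker and Tahvildar-Zadeh [BPST] proved homogeneous Strichartz estimates for $V\in C^1(\mathbb R^n\setminus0)$ under three hypotheses:

- (A1) $|V|\le C|x|^{-2}$;
- (A2) a positivity condition which, with (A1), implies (1.1);
- (A3) a repulsivity condition, namely (A2) with $V$ replaced by $-\partial_r(rV)$.

To my knowledge, the strongest later results for large critical potentials are the following.

- **Repulsive potentials.** Bouclet and Mizutani [BM] obtain all admissible Schrödinger estimates, including the double endpoint, for $V\in L^{n/2,\infty}$. They require that $|x|V$ and $x\cdot\nabla V$ lie in certain Morrey spaces, and that both $V$ and $-\partial_r(rV)$ be subcritical. A small perturbation in $L^{n/2,\infty}$ may be added.
- **Form-compact potentials.** Extending Goldberg [G] and Beceanu [Be], Mizutani [M] needs no repulsivity when $V$ lies in the closure of $C_c^\infty$ in $L^{n/2,\infty}$. This closure excludes inverse-square poles and tails. He assumes that there are no eigenvalues or resonances in $[0,\infty)$, and verifies this on $(0,\infty)$ for $V\in L^{n/2}$.
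- **Several poles.** Duyckaerts [D1] proves a high-energy cutoff resolvent estimate for compactly supported potentials with finitely many inverse-square poles, under structural and derivative conditions at the poles.

These results do not give global estimates even for a general potential with $0\le V\le C|x|^{-2}$.

### New results

We use the norm $\|V\|_*=\sup_{0<|S|<\infty}|S|^{2/n-1}\int_S|V|$ on $L^{n/2,\infty}$. The Sobolev and Hölder inequalities in Lorentz spaces give $\dot H^1\subset X$, $V:X\to X'$ and $X'\subset\dot H^{-1}$.

**Definition.** $\mathcal V(M,K)$ is the set of real $V$ with $\|V\|_*\le M$ and
$$\|\nabla v\|_2\le K\|Lv\|_{\dot H^{-1}}\qquad(v\in\dot H^1).\tag{1.2}$$

Since $L$ is symmetric, (1.2) says that $L:\dot H^1\to\dot H^{-1}$ is invertible; in other words, zero energy is regular. The class is invariant under translations and under $V\mapsto\tau^2V(\tau\,\cdot)$.

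Let $H$ be $L$ with domain $\{v\in H^1:Lv\in L^2\}$. It is self-adjoint by Lemma 2.1. Put $R(z)=(H-z)^{-1}$ and $\Pi=1_{(0,\infty)}(H)$.

**Theorem 1.** Let $V\in\mathcal V(M,K)$. Then $\Pi$ is the projection onto the absolutely continuous subspace of $H$. The following estimates hold, with constants depending only on $n,M,K$ and the exponents.

(a) For $z\notin\mathbb R$ and $f\in L^2\cap X'$, we have $\|R(z)\Pi f\|_X\lesssim\|f\|_{X'}$.

(b) Let $\Gamma F(t)=\int_{-\infty}^te^{-i(t-s)H}\Pi F(s)\,ds$. Then
$$\|e^{-itH}\Pi f\|_{L^2_tX}\lesssim\|f\|_2,\qquad\|\Gamma F\|_{L^2_tX}\lesssim\|F\|_{L^2_tX'}.\tag{1.3}$$
If $(\alpha,\beta)$ and $(\tilde\alpha,\tilde\beta)$ both satisfy $2\le\alpha\le\infty$ and $2/\alpha+n/\beta=n/2$, then
$$\|e^{-itH}\Pi f\|_{L^\alpha_tL^\beta_x}\lesssim\|f\|_2,\qquad\|\Gamma F\|_{L^\alpha_tL^\beta_x}\lesssim\|F\|_{L^{\tilde\alpha'}_tL^{\tilde\beta'}_x}.$$

(c) Let $u=\cos(t\sqrt H)\Pi f+H^{-1/2}\sin(t\sqrt H)\Pi g$. If $2<\alpha\le\infty$, $2\le\beta<\infty$ and $\frac2\alpha+\frac{n-1}\beta\le\frac{n-1}2$, then
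$$\big\||D|^{\frac1\alpha+\frac n\beta-\frac{n-1}2}u\big\|_{L^\alpha_tL^\beta_x}\lesssim\|f\|_{\dot H^{1/2}}+\|g\|_{\dot H^{-1/2}}.$$

Condition (1.1) implies (1.2) with $K=1/\delta$, and also $\Pi=I$. This gives:

**Corollary 2.** For every subcritical $V\in L^{n/2,\infty}$, in particular every nonnegative one, estimates (a)–(c) hold with $\Pi=I$. The constants depend on $V$ only through $\|V\|_*$ and $\delta$.

So the theorems of [BPST] hold without (A3) and without differentiability, with (A1) weakened to $V\in L^{n/2,\infty}$ and (A2) weakened to (1.1). Two examples are:

- $V=a(x)|x|^{-2}$, for any bounded measurable $a$ with $\inf a>-(n-2)^2/4$;
- $V=\sum_ic_i|x-x_i|^{-2}$ with $c_i\ge0$ and $\sum c_i<\infty$, uniformly in the positions of the poles.

Theorem 1 also removes every hypothesis on $|x|V$ and $x\cdot\nabla V$ from the endpoint theorem of [BM]. For the potentials of [M], (1.2) follows from the absence of a zero eigenvalue or resonance, by the Fredholm alternative. Hence the admissible estimates of [M] need no assumption at positive energies. We do not treat the non-admissible estimates of [M], or the non-endpoint results of [BM] for Morrey potentials outside $L^{n/2,\infty}$.

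The main new ingredient is a uniqueness theorem of Rellich type.

**Theorem 3.** Let $V\in\mathcal V(M,K)$, and let $u\in H^1_{\rm loc}$ solve $Lu=u$. If $\|u\|_{L^2(|x|<T)}=O(T^{1/2-\gamma_0})$ as $T\to\infty$ for some $\gamma_0>0$, then $u=0$.

Positive eigenvalues were excluded for $V\in L^{n/2}$ by Ionescu and Jerison [IJ], and for a class containing $L^{n/2}+L^{(n+1)/2}$ by Koch and Tataru [KoT]. Those arguments use smallness of the potential on small balls and near infinity. The $L^{n/2,\infty}$ norm need not be small in either place.

Both hypotheses of Corollary 2 are sharp in the following sense.

**Proposition 4.** (a) Let $V\in L^{n/2,\infty}$, and let $H\ge0$ be a self-adjoint operator whose quadratic form extends $\mathcal Q|_{C_c^\infty}$. If the second estimate in (1.3) holds with $\Pi$ replaced by $I$, then $V$ is subcritical.

(b) Let $V_0\notin L^{n/2,\infty}$ be measurable. There is a locally bounded $V\ge0$, with $|\{V>t\}|\le|\{|V_0|>t\}|$ for all $t>0$, for which every homogeneous estimate in Theorem 1(b) with $\alpha<\infty$ fails.

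### Method

Three facts replace smallness. Condition (1.2) gives local elliptic estimates. At each scale, $V$ is non-negligible on only boundedly many cubes. Finally, $\mathcal V(M,K)$ is weakly compact. Compactness and scaling reduce the resolvent estimate to Theorem 3. For that theorem we first prove superexponential decay. We then blow up at one of the exceptional cubes and obtain a zero-energy solution that contradicts (1.2).

Several ideas are borrowed:

- Lemma 3.1 follows the argument of [KRS].
- The passage from $L^2$ to $L^p$ Carleman estimates, and the multipliers in Lemma 4.2, follow [KoT].
- Improving exponential decay by flattened weights goes back to Froese and Herbst [FH].
- Varying a linear weight to locate concentration is inspired by Wolff [W].
- Step 3 of Section 6 is in the spirit of [GS].
- The passage from resolvent to Strichartz estimates follows [Ka, RS, BPST, BM, DA].

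## 2. Preliminaries

Fix exponents by
$$p=\frac{2(n+1)}{n+3},\qquad\frac1d=\frac2n+\frac1{2n(n+1)},\qquad\frac1b=\frac1d+\frac1q.$$
Then $1<d<n/2$ and $1<b<q'<p<2<p'<q$. Also
$$\frac1p-\frac1{p'}=\frac2{n+1},\qquad\frac1b-\frac1{p'}<\frac2n.$$

Write $R_0(z)=(-\Delta-z)^{-1}$. We use these known estimates.

- **(F1)** For $z\notin[0,\infty)$, $\|R_0(z)\|_{L^p\to L^{p'}}\lesssim|z|^{-1/(n+1)}$ and $\|R_0(z)\|_{X'\to X}\lesssim1$. See [KRS] and [M, Proposition 1.1].
- **(F2)** (Stein–Tomas) Convolution with the Fourier transform of surface measure on the unit sphere maps $L^p$ to $L^{p'}$.
- **(F3)** (Agmon–Hörmander) $\|1_{|x|<T}R_0(1\pm i\varepsilon)1_{|x|<T}\|_{L^2\to L^2}\lesssim T$ for $T\ge1$ and $\varepsilon>0$. See [H, Chapter XIV].
- **(F4)** Theorem 1(b) and (c) hold for $V=0$. See [KeT], whose Theorem 10.1 gives (1.3).

For $j\in\mathbb Z^n$, let $Q_j$ and $Q_j^*$ be the cubes centred at $j$ with sides $1$ and $3$. Define
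$$\|f\|_Y=\Big(\sum_j\|f\|_{L^b(Q_j)}^p\Big)^{1/p},\qquad a_j=\|V\|_{L^d(Q_j)}.$$
Then $X'\subset L^b+L^p\subset Y$, and
$$\|Vv\|_{L^b(Q_j)}\le a_j\|v\|_{L^q(Q_j)}.\tag{2.1}$$
Until Section 8, $V\in\mathcal V(M,K)$, and constants may depend on $n,M,K$.

**Lemma 2.1.** If $v\in H^1_{\rm loc}$ and $Lv=F_0+\operatorname{div}F_1$, then
$$\|v\|_{H^1(Q_j)}+\|v\|_{L^q(Q_j)}\lesssim\big\||v|+|F_0|+|F_1|\big\|_{L^2(Q_j^*)}.\tag{2.2}$$
For $z\notin\mathbb R$, $L-z:H^1\to H^{-1}$ is invertible, with bounds uniform in $V\in\mathcal V(M,K)$ and locally uniform in $z$. The operator $H$ is self-adjoint.

*Proof.* Take $\chi\in C_c^\infty(Q_j^*)$ equal to $1$ on $Q_j$. Applying (1.2) to
$$L(\chi v)=\chi Lv-2\operatorname{div}(v\nabla\chi)+v\Delta\chi$$
gives (2.2). Square-summing in $j$ gives
$$\|v\|_{H^1}\lesssim\|v\|_2+\|Lv\|_{H^{-1}}.\tag{2.3}$$
Also $|\operatorname{Im}z|\,\|v\|_2^2\le\|(L-z)v\|_{H^{-1}}\|v\|_{H^1}$. So $L-z$ and its adjoint $L-\bar z$ are bounded below, and hence invertible.

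On $L^2$, the operator $(L-i)^{-1}$ has injective adjoint, so its range $D(H)$ is dense. Finally, $H$ is symmetric and $H\pm i$ are onto. ∎

**Lemma 2.2.** The $N$-th largest of the numbers $a_j$ is $O(N^{-2/n})$. In particular, $\|a\|_{\ell^s}\lesssim_s1$ for every $s>n/2$.

*Proof.* Since $d<n/2$, we have $\int_S|V|^d\lesssim|S|^{1-2d/n}$. Apply this to unions of $N$ cubes. ∎

**Lemma 2.3.** Every sequence $V_m\in\mathcal V(M,K)$ has a subsequence converging weakly in $L^d_{\rm loc}$ to some $V\in\mathcal V(M,K)$. If also $v_m\rightharpoonup v$ in $H^1_{\rm loc}$, then $V_mv_m\to Vv$ in distributions along this subsequence.

*Proof.* Weak compactness gives a limit $V$ with $\|V\|_*\le M$. Since $d'<q$, Rellich's theorem gives $v_m\to v$ in $L^{d'}_{\rm loc}$, which proves the last assertion.

Given $F\in\dot H^{-1}$, apply that assertion to a weakly convergent subsequence of $v_m=(-\Delta+V_m)^{-1}F$. The limit satisfies $Lv=F$ and $\|\nabla v\|_2\le K\|F\|_{\dot H^{-1}}$. Thus, for $\phi\in\dot H^1$,
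$$|\langle\phi,F\rangle|=|\langle L\phi,v\rangle|\le K\|L\phi\|_{\dot H^{-1}}\|F\|_{\dot H^{-1}},$$
which is (1.2). ∎

## 3. Constant coefficient estimates

Let $0\le E\le1$ and $P=-\Delta-E$. For $k\in\mathbb R^n\setminus0$, the operator $P_k=e^{k\cdot x}Pe^{-k\cdot x}$ has symbol $|\xi|^2-\kappa^2+2ik\cdot\xi$, where $\kappa^2=|k|^2+E$. Put $\sigma(\xi)=\operatorname{sgn}(k\cdot\xi)$.

**Lemma 3.1.** Suppose $A^{-1}\le\kappa^2\le A$ and $0<\varepsilon\le1$. The multiplier $G=G_{k,\varepsilon}=(P_k+i\varepsilon\sigma(D))^{-1}$ satisfies
$$\|Gf\|_{p'}+\varepsilon^{1/2}\|Gf\|_{H^1}\lesssim_A\|f\|_p,\qquad\|Gf\|_{p'}\lesssim_A\varepsilon^{-1/2}\|f\|_2.$$

*Proof.* By (F1), for real $t\ne0$,
$$|t|\,\|R_0(\kappa^2+it)f\|_2^2=|\operatorname{Im}\langle R_0(\kappa^2+it)f,f\rangle|\lesssim\|f\|_p^2.\tag{3.1}$$
The symbols of $G$ and $G^*$ are bounded in modulus by that of $R_0(\kappa^2+i\varepsilon)$. This gives the $L^p\to L^2$ bound and, by duality, the $L^2\to L^{p'}$ bound. For $|\xi|^2\ge2A$ the symbol is $O(\langle\xi\rangle^{-2})$. Since $L^p\subset H^{-1}$, the $H^1$ bound follows.

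For the $L^p\to L^{p'}$ bound, first suppose $\hat f$ is supported in a slab $2^j\le\pm k\cdot\xi<2^{j+1}$. Put $t=\pm(2^{j+1}+\varepsilon)$. On the slab, $2k\cdot\xi+\varepsilon\sigma(\xi)$ lies between $t$ and $2t$. So the symbol of $G-R_0(\kappa^2-it)$ is bounded there by
$$\frac{|t|}{(|\xi|^2-\kappa^2)^2+t^2}.$$
Cauchy–Schwarz, (3.1) and (F1) now give $|\langle Gf,g\rangle|\lesssim\|f\|_p\|g\|_p$.

A general $f$ is the sum of its slab pieces $f_\iota$. Since $p\le2\le p'$, the Littlewood–Paley inequality in the direction of $k$ gives
$$\|Gf\|_{p'}^2\lesssim\sum_\iota\|Gf_\iota\|_{p'}^2\lesssim\sum_\iota\|f_\iota\|_p^2\lesssim\|f\|_p^2.\qquad∎$$

For $v\in L^2$ we have $v=GP_kv+i\varepsilon G\sigma(D)v$. Hence
$$\|v\|_{p'}\lesssim\varepsilon^{-1/2}\|P_kv\|_2+\varepsilon^{1/2}\|v\|_2,\qquad\|v\|_{p'}\lesssim\|P_kv\|_p,\tag{3.2}$$
where the second bound comes from letting $\varepsilon\to0$.

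To pass from $L^p$ to $Y$, let $\Theta$ be the Newton kernel smoothly truncated to the unit ball. Then $-\Delta\Theta=\delta_0-\varrho$, with $\varrho$ smooth and supported in that ball. Since $1/b-1/p'<2/n$, Young's inequality bounds the $L^{p'}(Q_j)$ norms of $\Theta*f$ and $\varrho*f$ by $C\|f\|_{L^b(Q_j^*)}$. Therefore, for $|z|\le1$,
$$\|w\,(\Theta*f)\|_{L^p\cap L^{p'}}+\big\|w\big(f-(-\Delta-z)\Theta*f\big)\big\|_p\lesssim\|wf\|_Y.\tag{3.3}$$
Here $w>0$ is any weight that changes by a bounded factor over unit distances near $\operatorname{supp}f$.

Subtracting $\Theta*f$ from $v$, with $f=(-\Delta-z)v$ or $f=Pv$, and using (F1) or (3.2), we obtain
$$\|v\|_{p'}\lesssim\|(-\Delta-z)v\|_Y\qquad(v\in L^2,\ |z|=1,\ z\notin\mathbb R),\tag{3.4}$$
$$\|e^{k\cdot x}v\|_{p'}\lesssim\|e^{k\cdot x}Pv\|_Y\qquad(e^{k\cdot x}v\in L^2,\ 1\le|k|\le2).\tag{3.5}$$
The constant in (3.5) is uniform in $E\in[0,1]$.

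## 4. Carleman estimates near infinity

Fix $E\in[0,1]$ and $A\ge2$. Call positive continuous functions $(w,\lambda)$ on $\mathbb R^n\setminus0$ an *$(A,r_0)$-pair* if the following two conditions hold.

(i) For each $|y|\ge r_0$ we have $1\le\lambda(y)\le|y|/4$. There is also $k_y\ne0$ with $A^{-1}\le|k_y|^2+E\le A$ such that, for $|x-y|\le2\lambda(y)$,
$$\frac{\lambda(x)}{\lambda(y)}\in[A^{-1},A],\qquad\frac{w(x)}{w(y)e^{k_y\cdot(x-y)}}\in[A^{-1},A].$$

(ii) For all $v\in C_c^\infty(|x|>r_0)$,
$$\|w\lambda^{-1/2}(|v|+|\nabla v|)\|_2\le A\|w\lambda^{1/2}Pv\|_2.$$

**Proposition 4.1.** There are $r_1$ and $C$, depending only on $V,A,r_0$, such that every $(A,r_0)$-pair satisfies
$$\|w\lambda^{-1/2}v\|_2\le C\|w\lambda^{1/2}(L-E)v\|_2$$
for all $v\in H^1$ compactly supported in $|x|>r_1$ with $Lv\in L^2$.

*Proof.* Write $\mathcal N(v)=\|wv\|_{p'}+\|w\lambda^{-1/2}v\|_2$.

Given a compact subset of $\{|x|>r_0\}$, choose a maximal family of its points $y_j$ for which the balls $B(y_j,\lambda_j/(2A))$ are disjoint, where $\lambda_j=\lambda(y_j)$. By (i), the balls $B_j=B(y_j,\lambda_j)$ cover the set, and their doubles have bounded overlap. Choose $\chi_j\in C_c^\infty(2B_j)$ equal to $1$ on $B_j$, with $|\nabla^i\chi_j|\lesssim\lambda_j^{-i}$. Put $k_j=k_{y_j}$ and $e_j(x)=w(y_j)e^{k_j\cdot(x-y_j)}$.

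*Step 1. If $h\in H^2$ is compactly supported in $|x|>r_0$, then $\mathcal N(h)\lesssim\|w\lambda^{1/2}Ph\|_2$.*

Cover $\operatorname{supp}h$ as above. Apply the first bound in (3.2) to $e_j\chi_jh$, with $\varepsilon=1/\lambda_j$:
$$\|wh\|_{L^{p'}(B_j)}\lesssim\|w\lambda^{1/2}Ph\|_{L^2(2B_j)}+\|w\lambda^{-1/2}(|h|+|\nabla h|)\|_{L^2(2B_j)}.$$
Sum using $\ell^2\subset\ell^{p'}$, and apply (ii).

*Step 2. If $f\in L^p$ is compactly supported in $|x|>2r_0$, there is $g\in H^1$, compactly supported in $|x|>r_0$, with*
$$\mathcal N(g)+\|w\lambda^{1/2}(Pg-f)\|_2\lesssim\|wf\|_p.$$

Cover $\operatorname{supp}f$, and write $f=\sum f_j$, where the $f_j$ are carried by disjoint subsets of the $B_j$. Put
$$g_j=G_{k_j,1/\lambda_j}(e_jf_j),\qquad g=\sum_je_j^{-1}\chi_jg_j.$$
With $\sigma_j(\xi)=\operatorname{sgn}(k_j\cdot\xi)$, we have
$$Pg-f=\sum_je_j^{-1}\big([P_{k_j},\chi_j]g_j-i\lambda_j^{-1}\chi_j\sigma_j(D)g_j\big).$$
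The $j$-th parenthesis is supported in $2B_j$ and has $L^2$ norm $\lesssim\lambda_j^{-1}\|g_j\|_{H^1}$. By Lemma 3.1,
$$\|g_j\|_{p'}+\lambda_j^{-1/2}\|g_j\|_{H^1}\lesssim\|wf_j\|_p.$$
Bounded overlap and $\ell^p\subset\ell^2\subset\ell^{p'}$ finish this step.

*Step 3.* Take $r_1\ge10(r_0+n)$ and let $F=(L-E)v$, so that $Pv=F-Vv$. Put
$$v_0=-\Theta*(Vv),\qquad f=-Vv-Pv_0.$$
By (3.3) and $\lambda\ge1$, we have $\mathcal N(v_0)+\|wf\|_p\lesssim\|wVv\|_Y$. Take $g$ from Step 2. Then $h=v-v_0-g$ satisfies $Ph=F+f-Pg\in L^2$, so $h\in H^2$. Step 1 yields
$$\mathcal N(v)\lesssim\|w\lambda^{1/2}F\|_2+\|wVv\|_Y.$$
By (2.1), (2.2) and Hölder's inequality for sequences,
$$\|wVv\|_Y\lesssim\|(a_j)_{|j|>r_1/2}\|_{\ell^{(n+1)/2}}\big(\|wv\|_{p'}+\|wF\|_2\big).$$
The first factor tends to zero as $r_1\to\infty$, by Lemma 2.2. For large $r_1$ we can therefore absorb $\|wv\|_{p'}$ into the left side. ∎

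We need two families of pairs. Write $r=|x|$.

**Lemma 4.2.** Let $E=1$ and $0<\gamma\le1/2$. There are $\eta>0$, $A$ and $r_0$ such that, for all $0<\delta\le1$, the following defines an $(A,r_0)$-pair:
$$\psi=\gamma\log r+\frac{\eta r}{1+\delta r},\quad h=r\psi',\quad\lambda=\frac r4\sqrt{\frac\gamma h},\quad w=\lambda^{1/2}r^{-1/2}e^\psi.$$

*Proof.* Take $\eta\le1\le r_0$. For $r\ge1$ we have $\gamma\le h\le2r$ and $|rh'|\le h$. Hence $|\nabla^2\psi|\lesssim h/r^2\approx\lambda^{-2}$. So (i) holds for large $r_0$, with $k_y=\nabla\psi(y)$.

For (ii), take $u\in C_c^\infty(r>r_0)$. Put $\varphi=\psi-\log r$ and
$$v=e^\varphi r^{(n-1)/2}u,\qquad F=e^\varphi r^{(n-1)/2}Pu.$$
As functions of $r$ with values in $L^2(S^{n-1})$, these satisfy
$$-v''+2\varphi'v'-(1+\Phi)v+r^{-2}\Lambda v=F,$$
where $\Phi=\varphi'^2-\varphi''$ and $\Lambda=-\Delta_{S^{n-1}}+\frac{(n-1)(n-3)}4$. Pair this equation with $2r^2v'$ and with $rv$, and integrate by parts. Since $r\varphi'=h-1$, we get
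$$\int r\big[(4h-2)\|v'\|^2+(2+2\Phi+r\Phi')\|v\|^2\big]dr=2\operatorname{Re}\int r^2\langle F,v'\rangle dr,$$
$$\int r\big[\|v'\|^2+r^{-2}\langle\Lambda v,v\rangle-(1+\varphi'^2+\varphi'/r)\|v\|^2\big]dr=\operatorname{Re}\int r\langle F,v\rangle dr.$$

Uniformly in $\delta$, we have $|\varphi'|+r|\varphi''|+r^2|\varphi'''|\lesssim\eta+r_0^{-1}$. Add $2-\gamma$ times the second identity to the first. The left side becomes
$$\int r\big[(4h-\gamma)\|v'\|^2+(2-\gamma)r^{-2}\langle\Lambda v,v\rangle+\big(\gamma+O(\eta+r_0^{-1})\big)\|v\|^2\big]dr.$$
Note that $4h-\gamma\ge3h$. For small $\eta$ and large $r_0$, Cauchy–Schwarz gives
$$\int r\big(\|v\|^2+\|v'\|^2+r^{-2}\langle\Lambda v,v\rangle\big)dr\lesssim_\gamma\int r^3h^{-1}\|F\|^2dr.$$
Since $re^{2\varphi}=w^2/\lambda$ and $r^2/h\approx\lambda^2$, this is (ii) for $u$. ∎

**Lemma 4.3.** Let $E\in[0,1]$, $\rho>0$ and $|k_0|>3\rho$. There are $\eta\in(0,\rho/2)$, $A$ and $r_0$ such that, for all $0<\delta\le1$, the following defines an $(A,r_0)$-pair:
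$$\psi=(\rho-\eta)r+\frac{2\eta r}{1+\delta r},\quad\varphi=k_0\cdot x+\psi,\quad\lambda=r^{1/2},\quad w=\lambda^{-1/2}e^\varphi.$$

*Proof.* Constants here depend on $k_0$ and $\rho$, but not on $\eta$, $\delta$ or $r_0$. Put $\nu=\nabla\varphi$ and $\omega=x/r$. Let $\xi^\perp$ be the component of a vector $\xi$ orthogonal to $\omega$.

We have $\psi'\in[\rho-\eta,\rho+\eta]$ and $r|\psi''|\lesssim\eta$. Thus $|\nu|\approx1$, and
$$\nabla^2\varphi(\xi,\bar\xi)=r^{-1}\psi'|\xi^\perp|^2+O(\eta/r)|\xi|^2.$$
Also $|\nabla^i\varphi|\lesssim r^{1-i}$ for $1\le i\le4$. In particular (i) holds for large $r_0$, with $k_y=\nu(y)$.

Write $e^\varphi Pe^{-\varphi}=\mathcal S+\mathcal A$, where $\mathcal S=-\Delta-|\nu|^2-E$ and $\mathcal A=2\nu\cdot\nabla+\Delta\varphi$. For $v\in C_c^\infty(r>r_0)$, set
$$I=\int\frac{|\nabla v|^2+|v|^2}r,\qquad\mathcal E=\|(\mathcal S+\mathcal A)v\|_2^2+(\eta+r_0^{-1})I.$$
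The commutator identity
$$\|(\mathcal S+\mathcal A)v\|_2^2=\|\mathcal Sv\|_2^2+\|\mathcal Av\|_2^2+\int4\nabla^2\varphi(\nabla v,\nabla\bar v)+\big(4\nabla^2\varphi(\nu,\nu)-\Delta^2\varphi\big)|v|^2$$
implies
$$\|\mathcal Sv\|_2^2+\int\frac{|\nu\cdot\nabla v|^2+|(\nabla v)^\perp|^2+|\nu^\perp|^2|v|^2}r\lesssim\mathcal E.\tag{4.1}$$
Since $(\omega\cdot\nu)\partial_rv=\nu\cdot\nabla v-\nu^\perp\cdot(\nabla v)^\perp$, it follows that
$$\int r^{-1}(\omega\cdot\nu)^2|\nabla v|^2\lesssim\mathcal E.$$

Let $\mu$ be real with $|\mu|+r|\nabla\mu|\lesssim1$. Pairing $\mathcal Sv$ with $\mu v/r$ gives
$$\Big|\int\frac\mu r\big(|\nabla v|^2-(|\nu|^2+E)|v|^2\big)\Big|\lesssim\mathcal E.$$
With $\mu=(\omega\cdot\nu)^2$, this yields $\int r^{-1}(\omega\cdot\nu)^2|v|^2\lesssim\mathcal E$. Adding the last term of (4.1) gives $\int r^{-1}|v|^2\lesssim\mathcal E$. The choice $\mu=1$ then gives $I\lesssim\mathcal E$.

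For small $\eta$ and large $r_0$ we conclude that $I\lesssim\|(\mathcal S+\mathcal A)v\|_2^2$. This is (ii) for $e^{-\varphi}v$. ∎

## 5. Proof of Theorem 3

Let $u\in H^1_{\rm loc}$ solve $Lu=Eu$, with $E\in[0,1]$. By Hölder's inequality, the set $\{k:e^{k\cdot x}u\in L^{p'}\}$ is convex. Let $U(u)$ be its interior. We have two implications:
$$\overline{B(k_0,\rho)}\subset U(u)\ \Longrightarrow\ e^{k_0\cdot x+\rho|x|}(|u|+|\nabla u|)\in L^2,\tag{5.1}$$
$$\langle x\rangle^{-1/2}e^{k_0\cdot x+\rho|x|}u\in L^2\ \Longrightarrow\ B(k_0,\rho)\subset U(u).\tag{5.2}$$
For (5.1), enclose a slightly larger ball in a polytope with vertices in $U(u)$, then use Hölder's inequality and (2.2). For (5.2), apply (2.2) on each cube.

We apply Proposition 4.1 to
$$v_T=\zeta(x)\chi(x/T)u.$$
Here $\chi\in C_c^\infty$ equals $1$ near the origin. The smooth function $\zeta$ vanishes for $|x|\le r_1+1$ and equals $1$ for $|x|\ge r_1+2$. For large $T$, $(L-E)v_T$ is the sum of a fixed compactly supported $L^2$ function and an *outer error*. The outer error is supported where $|x|\approx T$, and is bounded by $CT^{-1}(|u|+|\nabla u|)$.

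**Lemma 5.1.** If $U(u)\ne\emptyset$, then $U(u)=\mathbb R^n$.

*Proof.* Otherwise $U=U(u)$ has a boundary point $k_1\ne0$. Choose $k_0\in U$ with $|k_0-k_1|<|k_1|/4$, and put $\rho=\operatorname{dist}(k_0,\partial U)$. Then $|k_0|>3\rho>0$.

Apply Proposition 4.1 to $v_T$ with the pairs of Lemma 4.3. Both $r_1$ and $C$ are independent of $\delta$. For fixed $\delta$,
$$w\lambda^{1/2}=e^\varphi\lesssim_\delta e^{k_0\cdot x+(\rho-\eta)|x|}.$$
By (5.1), the contribution of the outer error tends to zero as $T\to\infty$. Now let $\delta\to0$. Monotone convergence gives $\langle x\rangle^{-1/2}e^{k_0\cdot x+(\rho+\eta)|x|}u\in L^2$. By (5.2), $B(k_0,\rho+\eta)\subset U$, which contradicts the choice of $\rho$. ∎

**Lemma 5.2.** If $U(u)\ne\emptyset$, then $u=0$.

*Proof.* By Lemma 5.1, $U(u)=\mathbb R^n$, so $u\in H^1$ by (5.1). If $E=0$, then (1.2) gives $u=0$. This settles the case $E=0$ for every potential in $\mathcal V(M,K)$.

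Suppose now that $E>0$ and $u\ne0$. Put $u_m(x)=u(x/m)$ and $V_m(x)=m^{-2}V(x/m)$. Then $V_m\in\mathcal V(M,K)$ and $(-\Delta+V_m)u_m=m^{-2}Eu_m$.

Fix $m$, and let $a_j$ be the numbers associated with $V_m$. For $k$ in the shell $\Sigma=\{1\le|k|\le2\}$, put
$$c_j(k)=e^{k\cdot j}\|u_m\|_{L^2(Q_j^*)}.$$
By (3.5), (2.1) and (2.2), uniformly in $m$ and $k$,
$$\|c(k)\|_{\ell^{p'}}\lesssim\|e^{k\cdot x}u_m\|_{p'}\lesssim\|(a_jc_j(k))_j\|_{\ell^p}.$$
All these quantities are finite.

Let $J$ consist of the $N$ indices with largest $a_j$. By Lemma 2.2,
$$\|(a_j)_{j\notin J}\|_{\ell^{(n+1)/2}}\lesssim N^{\frac2{n+1}-\frac2n}.$$
Choose $N$ large, independently of $m$ and $k$. By Hölder's inequality the indices outside $J$ can be absorbed, and we obtain
$$\|e^{k\cdot x}u_m\|_{p'}\le C\max_{j\in J}c_j(k)\qquad(k\in\Sigma).$$

Some $j_m\in J$ attains this maximum for all $k$ in a closed set $\Sigma_m\subset\Sigma$ with $|\Sigma_m|\ge|\Sigma|/N$. Since $u_m\ne0$, its norm on $Q_{j_m}^*$ is nonzero. Translate $u_m$ and $V_m$ by $j_m$ and normalize, keeping the same notation. Then
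$$\|u_m\|_{L^2(Q_0^*)}=1,\qquad\|e^{k\cdot x}u_m\|_{p'}\le C\quad(k\in\Sigma_m).\tag{5.3}$$

By (5.3) and (2.2), $(u_m)$ is bounded in $H^1_{\rm loc}$. Pass to a subsequence using Lemma 2.3 and Rellich's theorem. The limits satisfy
$$V_\infty\in\mathcal V(M,K),\qquad(-\Delta+V_\infty)u_\infty=0,\qquad\|u_\infty\|_{L^2(Q_0^*)}=1.$$
The set of $k$ that lie in infinitely many $\Sigma_m$ of this subsequence has measure at least $|\Sigma|/N$. For each such $k$, (5.3) and Fatou's lemma give $e^{k\cdot x}u_\infty\in L^{p'}$.

A convex set of positive measure has nonempty interior, so $U(u_\infty)\ne\emptyset$. The case $E=0$ now gives $u_\infty=0$, a contradiction. ∎

*Proof of Theorem 3.* Choose $0<\gamma<\min(\gamma_0,1/2)$. Apply Proposition 4.1 to $v_T$ with the pairs of Lemma 4.2. For fixed $\delta$, we have $w\lambda^{1/2}\lesssim_\delta r^{1/2+\gamma}$. By the hypothesis and (2.2), the outer error contributes $O(T^{\gamma-\gamma_0})$.

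Let $T\to\infty$ and then $\delta\to0$. We get $\langle x\rangle^{-1/2}e^{\eta|x|}u\in L^2$. Thus $0\in U(u)$ by (5.2), and Lemma 5.2 gives $u=0$. ∎

## 6. The uniform resolvent estimate

**Proposition 6.1.** $\|R(z)\|_{X'\to X}\le C(n,M,K)$ whenever $\operatorname{Re}z\ge0$ and $z\notin\mathbb R$.

*Proof.* By scaling and conjugation, we may assume $|z|=1$ and $\operatorname{Im}z>0$. If the assertion fails, there are $V_m\in\mathcal V(M,K)$, numbers $z_m$ of this form and $u_m\in H^1$ with
$$\|u_m\|_X=1,\qquad f_m:=(-\Delta+V_m-z_m)u_m\to0\ \text{ in }X'.$$
Lemma 2.1 forces $z_m\to1$.

*Step 1: the sequence concentrates on a cube.* Put $h_m=(z_m-i)R_0(i)u_m$. Since $W^{2,p'}\subset X$, we have $\|h_m\|_X\lesssim\|u_m\|_{p'}$. Also
$$(-\Delta+V_m-i)(u_m-h_m)=f_m-V_mh_m.$$
Lemma 2.1 and then (3.4) give
$$1=\|u_m\|_X\lesssim\|f_m\|_{X'}+\|u_m\|_{p'}\lesssim\|f_m\|_{X'}+\|V_mu_m\|_Y.$$

Because $1/p<2/n+1/q$, there are finite $s>n/2$ and $t>q$ with $1/s+1/t=1/p$. By (2.1) and Lemma 2.2,
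$$\|V_mu_m\|_Y\lesssim\|u_m\|_q^{q/t}\sup_j\|u_m\|_{L^q(Q_j)}^{1-q/t}.$$
So the supremum is bounded below for large $m$. By (2.2), after translations, $\|u_m\|_{L^2(Q_0^*)}\ge c>0$.

*Step 2: the limit is outgoing.* By (2.2), $(u_m)$ is bounded in $H^1_{\rm loc}$. Along a subsequence, Lemma 2.3 gives $V\in\mathcal V(M,K)$ and a nonzero $u\in X\cap H^1_{\rm loc}$ with $Lu=u$. The sequence $g_m=f_m-V_mu_m$ is bounded in $X'$ and converges in distributions to $g=-Vu$. Hence it converges weakly in $X'$.

Let $\phi\in C_c^\infty$, and let $z\to1$ from the upper or the lower half-plane. By the Hankel function formula for the kernel, $R_0(z)\phi$ converges pointwise and is dominated by $C\langle x\rangle^{-(n-1)/2}\in X$. With (F1), this shows that $R_0(z)\to R_0(1\pm i0)$ strongly as operators $X'\to X$.

Passing to the limit in $\langle u_m,\phi\rangle=\langle g_m,R_0(\bar z_m)\phi\rangle$ gives $u=R_0(1+i0)g$. Thus $u^\varepsilon:=R_0(1+i\varepsilon)g\to u$ in $X$. Since $V$ is real,
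$$\varepsilon\|u^\varepsilon\|_2^2=\operatorname{Im}\langle u^\varepsilon,g\rangle\longrightarrow-\operatorname{Im}\int V|u|^2=0.\tag{6.1}$$

*Step 3: improved decay.* For $1/2\le\rho\le2$, put
$$D(\rho)=(2\pi)^{-n}\int_{|\xi|=\rho}|\hat g|^2\,dS=\langle\mathcal K_\rho*g,g\rangle,$$
where $\mathcal K_\rho$ is the inverse Fourier transform of surface measure on $|\xi|=\rho$.

Since $|\nabla\mathcal K_1(x)|\lesssim\langle x\rangle^{-(n-1)/2}$ and $n\ge3$, we have $\|\mathcal K_\rho-\mathcal K_1\|_\infty\lesssim|\rho-1|$. By (F2), convolution with $\mathcal K_\rho-\mathcal K_1$ is also uniformly bounded from $L^p$ to $L^{p'}$. As $1<q'<p$, real interpolation gives, for some $\theta\in(0,1)$,
$$|D(\rho)-D(1)|\lesssim|\rho-1|^\theta.$$

Since $g\in H^{-1}$, Plancherel's theorem gives
$$\varepsilon\|u^\varepsilon\|_2^2=\int_{1/2}^2\frac{\varepsilon D(\rho)}{(\rho^2-1)^2+\varepsilon^2}\,d\rho+O(\varepsilon).$$
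By (6.1), $D(1)=0$. Therefore $\|u^\varepsilon\|_2\lesssim\varepsilon^{(\theta-1)/2}$ for $\varepsilon\le1$.

Taking imaginary parts in (F3), as in (3.1), gives $\|1_{|x|<T}R_0(1+i\varepsilon)\|_{L^2\to L^2}\lesssim(T/\varepsilon)^{1/2}$. Since $u^\varepsilon-u^{2\varepsilon}=-i\varepsilon R_0(1+i\varepsilon)u^{2\varepsilon}$,
$$\|u^\varepsilon-u^{2\varepsilon}\|_{L^2(|x|<T)}\lesssim T^{1/2}\varepsilon^{\theta/2}.$$
Sum over $\varepsilon=2^{-j}/T$, $j\ge1$, and add the bound for $u^{1/T}$. This gives $\|u\|_{L^2(|x|<T)}\lesssim T^{(1-\theta)/2}$. By Theorem 3, $u=0$, a contradiction. ∎

## 7. Proof of Theorem 1

The next lemma is immediate for subcritical $V$. In general it controls the negative spectrum, which we do not assume to be finite or bounded. Its first step is a simple case of Shneiberg's argument for the stability of invertibility.

**Lemma 7.1.** For $|s|\le1$, $\||H|^{s/2}f\|_2\approx\|f\|_{\dot H^s}$.

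*Proof.* By the Sobolev and Hölder inequalities in Lorentz spaces,
$$J(\zeta)=I+|D|^{\zeta-1}V|D|^{-\zeta-1}$$
is a uniformly bounded analytic family on $L^2$ for $|\operatorname{Re}\zeta|<1/4$. By (1.2), $\|J(0)^{-1}\|\le K$. Cauchy's estimate then gives $\|J(\zeta)^{-1}\|\le2K$ for $|\zeta|\le\theta$, where $\theta=\theta(n,M,K)\in(0,1/4)$.

For imaginary $\zeta$, the inverse is $|D|^{1+\zeta}L^{-1}|D|^{1-\zeta}$. Test this identity on functions whose Fourier transforms have compact support away from zero, and continue analytically to $\zeta=\theta$. By density,
$$\|L^{-1}F\|_{\dot H^{1+\theta}}\lesssim\|F\|_{\dot H^{\theta-1}}\qquad(F\in L^2\cap\dot H^{-1}).$$

Let $\Pi_j=1_{[4^j,4^{j+1})}(|H|)$, and let $\Delta_j$ be the corresponding projection for $-\Delta$. By (1.2), $\ker H=0$, so $\sum_j\Pi_j=I$.

If $f=\Pi_0f$, then (2.3) gives $\|Lf\|_{L^2\cap\dot H^{-1}}\lesssim\|f\|_2$. Hence $\|f\|_{\dot H^{1+\theta}}\lesssim\|f\|_2$. By scaling,
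$$\|\Delta_i\Pi_j\|\lesssim\min\big(1,2^{(j-i)(1+\theta)}\big),\qquad\text{so}\qquad2^{i-j}\|\Delta_i\Pi_j\|\lesssim2^{-\theta|i-j|}.$$
Schur's test yields $\|\nabla f\|_2\lesssim\||H|^{1/2}f\|_2$.

Conversely, let $f\in H^1$, and let $g$ lie in a finite sum of the ranges of the $\Pi_j$. With $g_1=H^{-1}|H|^{1/2}g$,
$$|\langle f,|H|^{1/2}g\rangle|=|\langle Lf,g_1\rangle|\lesssim\|\nabla f\|_2\|\nabla g_1\|_2\lesssim\|\nabla f\|_2\|g\|_2.$$
This proves the case $s=1$. Interpolation and duality give the others. ∎

### Part (a)

Let $W=|V|^{1/2}$, which maps $X\to L^2$ and $L^2\to X'$. We claim that, for $z\notin\mathbb R$,
$$R(z)\Pi=R_0(z)+R_0(z)W\mathcal T(z)WR_0(z)+B(z),\tag{7.1}$$
where $\mathcal T(z):L^2\to L^2$ and $B(z):\dot H^{-1}\to\dot H^1$ are uniformly bounded.

For $\operatorname{Re}z\ge0$, use $R=R_0-R_0VR_0+R_0VRVR_0$, which holds from $H^{-1}$ to $H^1$. With $S=\operatorname{sgn}V$, take
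$$\mathcal T=-S+SWRWS,\qquad B=-R(I-\Pi).$$
Proposition 6.1 bounds $\mathcal T$. Lemma 7.1 bounds $B$, because $|\mu-z|\ge|\mu|$ for $\mu<0$.

For $\operatorname{Re}z<0$, take $\mathcal T=0$ and $B=R\Pi-R_0$. Lemma 7.1 applies again, because $|\mu-z|\ge\mu$ for $\mu>0$.

Now (7.1) and (F1) prove (a). By Stone's formula, for intervals $\mathcal I\subset(0,\infty)$,
$$\|1_{\mathcal I}(H)f\|_2^2\lesssim|\mathcal I|\,\|f\|_{X'}^2.\tag{7.2}$$
So $H$ is absolutely continuous on the range of $\Pi$.

The potential $V$ is a limit in $L^d+L^\infty$ of bounded, compactly supported functions. Since $H^2\subset L^{b'}$ and $H^1\subset L^q$, the map $V:H^2\to H^{-1}$ is compact. Thus $R(i)-R_0(i)$ is compact, and the spectrum in $(-\infty,0)$ is discrete by Weyl's theorem. Hence $\Pi$ is the projection onto the absolutely continuous subspace.

### Part (b)

Let $F,G\in C_c^\infty(\mathbb R^{1+n})$, and take $\varepsilon$ so small that both are supported in $|t|\le1/\varepsilon$. Let $\Gamma^\varepsilon$ be $\Gamma$ with the extra factor $e^{-\varepsilon(t-s)}$. A subscript $0$ denotes the free operator.

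The function $\Gamma_0^\varepsilon F=e^{-\varepsilon t}\Gamma_0(e^{\varepsilon s}F)$ vanishes for $t<-1/\varepsilon$. So (F4) and its time reversal give, uniformly in $\varepsilon$,
$$\|\Gamma_0^\varepsilon F\|_{L^2X}\lesssim\|F\|_{L^2X'},\qquad\|(\Gamma_0^\varepsilon)^*G\|_{L^2X}\lesssim\|G\|_{L^2X'}.$$

Under the Fourier transform in time, $\Gamma^\varepsilon$ becomes $-iR(\tau+i\varepsilon)\Pi$. Insert (7.1) and apply Plancherel's theorem in the Hilbert spaces $L^2$ and $\dot H^{-1}$:
$$|\langle\Gamma^\varepsilon F,G\rangle|\lesssim|\langle\Gamma_0^\varepsilon F,G\rangle|+\|W\Gamma_0^\varepsilon F\|_{L^2L^2}\|W(\Gamma_0^\varepsilon)^*G\|_{L^2L^2}+\|F\|_{L^2\dot H^{-1}}\|G\|_{L^2\dot H^{-1}}.$$
The right side is $\lesssim\|F\|_{L^2X'}\|G\|_{L^2X'}$. Letting $\varepsilon\to0$ proves the second estimate in (1.3). The first follows by duality from
$$\Big\|\int e^{isH}\Pi F(s)\,ds\Big\|_2^2=2\operatorname{Re}\langle\Gamma F,F\rangle.$$

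By these estimates, unitarity and Minkowski's inequality, $\Gamma$ maps each of $L^1L^2$ and $L^2L^{q'}$ into both $L^\infty L^2$ and $L^2L^q$. Interpolation proves the rest of (b).

### Part (c)

We use Kato's criterion [Ka]: if $T$ is self-adjoint and $A$ is bounded, then
$$\int\|Ae^{itT}h\|^2dt\le2\pi\|h\|^2\sup_{\mathcal I}\frac{\|1_{\mathcal I}(T)A^*\|^2}{|\mathcal I|},$$
where the supremum is over bounded intervals.

Take $T=\sqrt{H\Pi}$ and $A=\min(W,N)\,H^{-1/4}1_{[1/N,\infty)}(H)$. By (7.2),
$$\|1_{\mathcal I}(T)A^*\|^2\lesssim\int_{\mu>0,\ \sqrt\mu\in\mathcal I}\mu^{-1/2}d\mu\le2|\mathcal I|.$$
By Lemma 7.1 and density, we may assume that $f$ and $g$ have compact spectral support in $(0,\infty)$. Letting $N\to\infty$ and using Lemma 7.1 gives
$$\|Wu\|_{L^2L^2}\lesssim\|f\|_{\dot H^{1/2}}+\|g\|_{\dot H^{-1/2}}.\tag{7.3}$$

The same argument for $-\Delta$, with the same weight $W$, gives by duality
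$$\Big\|\int e^{\pm is|D|}WF(s)\,ds\Big\|_{\dot H^{-1/2}}\lesssim\|F\|_{L^2L^2}.$$
Together with (F4), this bounds the operator
$$F\mapsto\int_{\mathbb R}\frac{\sin((t-s)|D|)}{|D|}WF(s)\,ds$$
from $L^2L^2$ into the space on the left of (c). Since $\alpha>2$, the Christ–Kiselev lemma [CK] gives the same bound with $\int_0^t$ in place of $\int_{\mathbb R}$.

Finally, apply Duhamel's formula to $(\partial_t^2-\Delta)u=-W(SWu)$, and use (7.3) and (F4). This completes the proof of Theorem 1. ∎

## 8. Proof of Proposition 4

**(a)** Let $f\in L^2\cap X'$ and $F(s)=1_{s<0}e^{\varepsilon s}f$. For $t<0$, we have $\Gamma F(t)=-ie^{\varepsilon t}(H-i\varepsilon)^{-1}f$. The assumed estimate therefore gives
$$|\langle(H-i\varepsilon)^{-1}f,f\rangle|\lesssim\|f\|_{X'}^2$$
uniformly in $\varepsilon>0$.

Add the real and imaginary parts, and use $\frac{\mu+\varepsilon}{\mu^2+\varepsilon^2}\ge\frac1{\mu+\varepsilon}$ for $\mu\ge0$. This gives $\langle(H+\varepsilon)^{-1}f,f\rangle\lesssim\|f\|_{X'}^2$. By Cauchy–Schwarz, for $v\in C_c^\infty$,
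$$|\langle v,f\rangle|^2\lesssim\big(\mathcal Q(v)+\varepsilon\|v\|_2^2\big)\|f\|_{X'}^2.$$
Hence $\|v\|_X^2\lesssim\mathcal Q(v)$, and so $\|\nabla v\|_2^2\le\mathcal Q(v)+C\|v\|_X^2\lesssim\mathcal Q(v)$.

**(b)** We use quasimodes, in the spirit of [D2]. Since $V_0\notin L^{n/2,\infty}$, for each $j\ge1$ there is $t_j>0$ with
$$(j/t_j)^{n/2}\le2^{-j}|\{|V_0|>t_j\}|.$$
Choose shells $S_j=\{\rho_j<|x-x_j|<2\rho_j\}$ of measure $(j/t_j)^{n/2}$, with the balls $B(x_j,2\rho_j)$ disjoint and locally finite. Then $V=\sum t_j1_{S_j}$ is locally bounded and satisfies the required bound on its distribution function.

Translate and rescale so that $x_j=0$ and $\rho_j=1$. This leaves the Strichartz constants unchanged. On $|x|<2$ the potential is now $\Lambda1_{|x|>1}$, with $\Lambda=c_nj$.

For large $\Lambda$, let $\phi$ be the positive normalized ground state of $-\Delta+\Lambda1_{|x|>1}$ on $\mathbb R^n$. Its eigenvalue $E_\Lambda$ is at most the first Dirichlet eigenvalue of the unit ball. Hence $\|\phi\|_{L^2(|x|>1)}\lesssim\Lambda^{-1/2}$. Since $\phi$ is subharmonic for $|x|>1$, Caccioppoli's inequality gives the same bound for $\nabla\phi$ on $5/4<|x|<7/4$.

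Take $\chi\in C_c^\infty(|x|<7/4)$ with $0\le\chi\le1$ and $\chi=1$ on $|x|\le5/4$. Then $\|(H-E_\Lambda)\chi\phi\|_2\lesssim\Lambda^{-1/2}$. By Duhamel's formula,
$$\|e^{-itH}\chi\phi\|_{L^2(|x|<1)}\ge\tfrac12\qquad\text{for }|t|\le c\Lambda^{1/2}.$$
Thus $\|e^{-itH}\chi\phi\|_{L^\alpha L^\beta}\gtrsim\Lambda^{1/(2\alpha)}$, while $\|\chi\phi\|_2\le1$. Letting $j\to\infty$ finishes the proof. ∎
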